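\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\cof}{\operatorname{cof}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{known}{Theorem}
\renewcommand{\theknown}{\Alph{known}}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title[Translators for super-affine-critical powers]{Translating hypersurfaces under flows by super-affine-critical powers of Gauss curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

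\begin{document}

\begin{abstract}
Let $n\ge2$ and $\frac1{n+2}<\alpha<\frac1{n+1}$. We prove that, up to translation, the translators of the $\alpha$-Gauss curvature flow in $\R^{n+1}$ are in bijection with the degenerate nonnegative quadratic forms on $\R^n$. Their moduli space is homeomorphic to $\R^{n(n+3)/2}$. This is a Liouville theorem for $\det D^2u=(1+|Du|^2)^{\gamma/2}$, $0<\gamma<1$, in every dimension and with no growth assumption. In the whole range $\frac1{n+2}<\alpha<\frac12$ we classify the translators whose height functions are doubling. The main tool is a monotonicity formula for the Monge--Amp\`ere equation that is sharp on solutions with two different growth rates.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $n\ge2$ and $\alpha>0$. Under the $\alpha$-Gauss curvature flow, a complete convex hypersurface in $\R^{n+1}$ moves with velocity $-K^\alpha\nu$, where $K$ is its Gauss curvature and $\nu$ is its outward unit normal. A translator is a solution that moves by translation. We normalize its velocity to be $e_{n+1}$, so that $K^\alpha=\la-\nu,e_{n+1}\ra$. With $\gamma:=n+2-\frac1\alpha$, its height function $u(x)$ and the Legendre dual $v(y)=u^*(y)$ solve
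\begin{equation}\label{eq:main}
\det D^2u=(1+|Du|^2)^{\gamma/2},\qquad \det D^2v=f:=(1+|y|^2)^{-\gamma/2}.
\end{equation}

For $\alpha>\frac12$, Urbas \cite{Ur} showed that translators correspond to bounded convex domains. At the affine-critical power $\alpha=\frac1{n+2}$ they are paraboloids, by the J\"orgens--Calabi--Pogorelov theorem; see \cite{Fi}. Below this power, B.~Choi, K.~Choi and S.~Kim \cite{CCK1,CCK2,CCK3} classified the translators when $n=2$. Each of those is asymptotic to a homogeneous function, and their moduli spaces are Euclidean spaces or cylinders.

Much less is known for $\frac1{n+2}<\alpha\le\frac12$. Jian and Wang \cite{JW} constructed infinitely many translators, and proved that all translators are entire graphs if $\alpha<\frac1{n+1}$. B.~Choi \cite{Ch} predicted that some of them grow at different rates in different directions. The classification and the sharp growth rates are recorded as open in \cite{Ch,CCK3}.

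The difficulty is that the level sets degenerate. After affine normalization, the limits at infinity solve $\det D^2w=|y'|^{-\gamma}$, where $y'$ consists of some of the coordinates. In the plane, a partial Legendre transform makes $\det D^2w=|y_1|^{-\gamma}$ linear, and this equation was analyzed by Daskalopoulos--Savin \cite{DS} and Jin--Xiong \cite{JX}. For $n\ge3$ the transformed equation is nonlinear. The monotonicity formula of Collins--Tong \cite{CT} holds in all dimensions, but it detects homogeneous solutions, whereas the limits here have two homogeneities.

\subsection{Main results}

From now on $\frac1{n+2}<\alpha<\frac12$, that is, $0<\gamma<n$. The range $\alpha<\frac1{n+1}$ corresponds to $\gamma<1$.

\begin{definition}
Let $u:\R^n\to\R\cup\{+\infty\}$ be convex, lower semicontinuous, and finite on some ball, and let $v=u^*$. The boundary of the epigraph of $u$ is a \emph{translator} if
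\[
|\partial v(F)|=\int_{F\cap\{v<\infty\}}f\,dy\qquad\text{for all Borel sets }F.
\]
It is \emph{doubling} if, after a translation, there is $\Lambda<\infty$ such that
\begin{equation}\label{eq:doubling}
u(0)=\min u=0,\qquad u(-2x)\le\Lambda u(x)\quad\text{for all }x\in\R^n .
\end{equation}
\end{definition}

This is the Alexandrov form of \eqref{eq:main}. It includes every smooth complete convex translator other than a vertical cylinder.

Let $\mathcal Q$ be the set of nonnegative quadratic forms on $\R^n$ of rank less than $\frac1\alpha-2$. Equivalently, the kernel has dimension $k>\gamma$. If $\alpha<\frac1{n+1}$, then $\mathcal Q$ consists of all degenerate nonnegative forms. Given $Q\in\mathcal Q$, choose orthonormal coordinates in $\R^n=\R^k\times\R^m$ with $Q(y)=\frac12\la By'',y''\ra$ and $B>0$. (If $m=0$, we put $\det B=1$.) Define
\[
U_Q(x)=\frac1p\Big(\frac{\det B}{p-1}\Big)^{\frac1{k-\gamma}}|x'|^p+\frac12\la B^{-1}x'',x''\ra,\qquad p=\frac{2k-\gamma}{k-\gamma}>2 .
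\]

\begin{theorem}[Existence and uniqueness]\label{thm:exist}
For each $Q\in\mathcal Q$ there is a translator $\Sigma_Q$, unique up to translation, whose height function satisfies $u/U_Q\to1$ as $|x|\to\infty$. It is a smooth, strictly convex, doubling, entire graph, and $u=U_Q+O(U_Q^{1-\delta})$ at infinity for some $\delta=\delta(n,\alpha)>0$.
\end{theorem}

\begin{theorem}[Classification]\label{thm:class}
Let $n\ge2$. If $\frac1{n+2}<\alpha<\frac1{n+1}$, then every translator is a translate of $\Sigma_Q$ for exactly one $Q\in\mathcal Q$. If $\frac1{n+1}\le\alpha<\frac12$, the same holds for every doubling translator.
\end{theorem}

The form is recovered from the translator by $Q(y)=\lim_{\lambda\to\infty}\lambda^{-2}v(\lambda y)$. By uniqueness, $\Sigma_Q$ has all the symmetries of $Q$. Hence each translator in Theorem \ref{thm:class} has $n$ orthogonal vertical hyperplanes of symmetry. The rotationally symmetric translator $\Sigma_0$ is the only one among them with $u/|x|^2\to\infty$.

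\begin{theorem}[Topology of the moduli space]\label{thm:top}
Let $\frac1{n+2}<\alpha<\frac1{n+1}$. The space of translators, with the topology of locally uniform convergence of height functions, is homeomorphic to $\R^{n+1}\times\mathcal Q$, and hence to $\R^{n(n+3)/2}$.
\end{theorem}

\begin{remark}
For $\alpha\ge\frac1{n+1}$ we do not classify the translators that fail \eqref{eq:doubling}. These include any translator that is not an entire graph. We also do not treat $\alpha=\frac12$.
\end{remark}

\subsection{Outline}

We work with the dual $v$. The proof has the following steps.
\begin{enumerate}[(1)]
\item Every affine blow-down of $v$ solves $\det D^2w=|y'|^{-\gamma}$ with $y'\in\R^k$, for some $k>\gamma$. We call $k$ its rank (Section \ref{sec:prelim}).
\item We introduce an entropy by integrating $e^{-u}$ in two stages, at a different temperature in each stage. It is monotone, and its dissipation vanishes only if $w$ splits off a quadratic form in $y''$. The remaining factor is handled by the formula of \cite{CT} and the uniqueness of shrinkers \cite{An,BCD}. So an explicit model of rank $k$ is also a blow-down (Section \ref{sec:entropy}).
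\item Closeness to a model propagates from high levels to lower ones (Section \ref{sec:linear}). This gives existence and uniqueness.
\item If $k$ is the maximal rank, the propagation continues down to a fixed level. This gives the classification (Section \ref{sec:proofs}). An induction on $k$ gives the topology (Section \ref{sec:top}).
\end{enumerate}
The new ingredient is step (2). Its proof builds on the approach of Brascamp and Lieb \cite{BL} to marginals of log-concave measures. Step (3) is an improvement-of-flatness argument, of the kind used for $n=2$ in \cite{DS}.

\section{Preliminaries and notation}\label{sec:prelim}

The letters $c,C$ denote positive constants, and $X\simeq Y$ means $cX\le Y\le CX$. Two sets are \emph{comparable} if each lies in a fixed dilate of the other. We write $|\xi|_A^2=\la A\xi,\xi\ra$. The \emph{weight} of a convex function $w$ is the density of its Monge--Amp\`ere measure $\mu$. A \emph{rescaling} of $w$ is a function $w(Ty)/t$, with $T\in GL(n)$ and $t>0$.

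For an integer $k\in(\gamma,n]$ we write $m=n-k$ and $y=(y',y'')\in\R^k\times\R^m$. Set
\[
d=2-\frac\gamma k\in(1,2),\qquad a=\frac1d\in\Big(\frac12,1\Big),\qquad \phi(y')=\frac{|y'|^d}{d\,(d-1)^{1/k}} .
\]
The \emph{model} of rank $k$ is $V=\phi(y')+\frac12|y''|^2$. The dual of $U_Q$ is $V_Q=(\det B)^{-1/k}\phi+Q$. Both $V$ and $V_Q$ have weight $|y'|^{-\gamma}$.

We use the comparison principle, Alexandrov's maximum principle and the weak continuity of Monge--Amp\`ere measures as in \cite{Fi}, together with two further results.

\begin{known}[Caffarelli \cite{Ca}; see \cite{Fi}]\label{thm:A}
Let the weight of $w$ be smooth and positive in an open set $\mathcal O$. If the contact set of $w$ with a supporting plane is not a single point, then it has no extreme point in $\mathcal O$. If $w$ is strictly convex in $\mathcal O$, then it is smooth there. In that case, if $w_i\to w$ locally uniformly and the weights converge smoothly in $\mathcal O$, then $w_i\to w$ in $C^\infty_{\rm loc}(\mathcal O)$.
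\end{known}

\begin{known}[Andrews \cite{An}, Brendle--Choi--Daskalopoulos \cite{BCD}]\label{thm:B}
Let $k\ge2$ and $\beta>\frac1{k+1}$. A smooth closed strictly convex hypersurface in $\R^k$ with $K^\beta=c\la x,\nu\ra$ is a sphere centered at the origin.
\end{known}

In particular, a finite solution $v$ of \eqref{eq:main} on $\R^n$ is smooth and strictly convex. Indeed, a contact set without extreme points would contain a line, and this forces $\mu=0$.

\subsection{Sections and blow-downs}

The dual form of \eqref{eq:doubling} is
\begin{equation}\label{eq:dual}
w(0)=\min w=0,\qquad w(-\Lambda y/2)\ge\Lambda w(y).
\end{equation}
We may assume $\Lambda\ge4$. This condition is preserved by rescalings and limits. We write $S_t=\{w<t\}$. The following lemma adapts an argument of Caffarelli \cite{Ca2}; compare \cite{JW}.

\begin{lemma}[Sections]\label{lem:sections}
\begin{enumerate}[(a)]
\item Let $w$ satisfy \eqref{eq:dual}. Suppose that $w$ is the dual of a translator, or is an entire function with bounded sections and weight $|y'|^{-\gamma}$. Then $w$ is finite, and for $t>0$ and $\lambda\ge1$,
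\[
-S_t\subset CS_t,\qquad \mu(S_t)|S_t|\simeq t^n,\qquad c\lambda^{1+c}w(y)\le w(\lambda y)\le C\lambda^Cw(y).
\]
The constants depend only on $n$ and $\Lambda$.
\item If $\gamma<1$, then every translator is doubling, with $\Lambda=\Lambda(n,\gamma)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $S=\{w<\min w+t\}$ be bounded. Suppose that $z+c(S-S)\subset S$, and put $S'=\frac12(S+z)$. The subgradients of $w$ on $S'$ lie in $Ct(S-S)^\circ$, so $\mu(S')|S|\le Ct^n$. If $w(y)\le\min w+t/2$, then $\partial w(S)$ contains the interior of $\frac t2(S-y)^\circ$, so $\mu(S)\ge(t/2)^n|(S-y)^\circ|$.

Assume now that $\mu(S)\le C\mu(S')$. Then $\mu(S)|S|\simeq t^n$ and $|(S-y)^\circ||S|\le C$. By John's lemma,
\begin{equation}\label{eq:inner}
y+c(S-S)\subset S\qquad\text{whenever }w(y)\le\min w+t/2 .
\end{equation}
If this holds for all $t$, then $w$ is finite everywhere.

(a) The sections are bounded, since \eqref{eq:doubling} forces $u$ to be finite. Condition \eqref{eq:dual} gives $-S_t\subset CS_t$ and the lower bound for $w(\lambda y)$. So we may take $z=0$. The weight is nonincreasing along rays, hence $\mu(S)\le2^n\mu(S')$. Now \eqref{eq:inner} gives $w((1+c)y)\le2w(y)$, and the upper bound follows.

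(b) Let $S$ be any bounded convex body, and let $y_0$ minimize $f$ on $\bar S$. The affine function $\ell(y)=(1+y\cdot y_0)(1+|y_0|^2)^{-1/2}$ satisfies $f\le|\ell|^{-\gamma}$, with equality at $y_0$. Since $\gamma<1$, John's lemma gives
\[
\int_Sf\le C|S|\big(\sup_S|\ell|\big)^{-\gamma}\le C|S|\inf_Sf .
\]
So $\mu(S)\le C\mu(S')$ when $z$ is the center of mass.

Translate so that $u$ is finite near $0$. Then $v$ has bounded sublevel sets, so it is finite, smooth and strictly convex. Translate again so that $v(0)=0$ and $Dv(0)=0$. By \eqref{eq:inner}, $v(-cy)\le2v(y)$. Next apply \eqref{eq:inner} to $v$ minus its tangent plane at $y$. The convex function
\[
g(s)=v((1-s)y)-v(y)+sy\cdot Dv(y)
\]
satisfies $g(1+c)\le2g(1)$, and so $cg'(1)\le g(1)$. This reads $v\le(1-c)\,y\cdot Dv$. Thus $v(\lambda y)\ge\lambda^{1+c}v(y)$ for $\lambda\ge1$, and \eqref{eq:dual} follows.
\end{proof}

Let $v$ be the dual of a doubling translator. The first two derivatives of $\log f$ are bounded. Put $N=1+\sup_{S_t}|Dv|$. Pogorelov's computation with the test function $(t-v)v_{ee}\exp(|Dv|^2/2N^2)$ gives $(t-v)|D^2v|\le C(N^2+tN)$ in $S_t$. With Lemma \ref{lem:sections} and \eqref{eq:main}, this shows that
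\begin{equation}\label{eq:poly}
u,\ v\text{ and their derivatives up to order two grow at most polynomially.}
\end{equation}

A \emph{blow-down} of $v$ is a locally uniform limit of $v(T_iy)/t_i$, with $t_i\to\infty$, that has bounded sections. If $T_iB_1$ is comparable to $S_{t_i}$, then a subsequence converges to a blow-down, by Lemma \ref{lem:sections}. Rescalings of blow-downs are blow-downs. By a diagonal argument, so are their limits, provided these have bounded sections.

\begin{lemma}[Limit equation]\label{lem:limit}
Let $v_i$ be duals of translators satisfying \eqref{eq:dual} with a common $\Lambda$. Suppose that $|T_i|\to\infty$ and $v_i(T_iy)/t_i\to w$, where $w$ has bounded sections. Write the weights of these rescalings as
\[
f_i=c_i(\epsilon_i^2+|A_iy|^2)^{-\gamma/2},\qquad A_i=T_i/|T_i|,\quad\epsilon_i=1/|T_i| .
\]
Then, along a subsequence, $A_i\to A$ with $\operatorname{rank}A>\gamma$, and $c_i\to c\in(0,\infty)$. The limit $w$ has weight $c|Ay|^{-\gamma}$, and it is smooth and strictly convex outside $\ker A$.
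\end{lemma}

\begin{proof}
After rotations, the $A_i$ are diagonal. The integrals $\int_{B_1}f_i$ are bounded. If $\operatorname{rank}A\le\gamma$, Fatou's lemma gives $c_i\to0$, so the measure of $w$ is supported on $\ker A$. The dual $w^*$ is finite by \eqref{eq:dual}, and $Dw^*\in\ker A$ almost everywhere. Then $w^*$ is constant along some direction, which is impossible because $w$ is finite.

So $\operatorname{rank}A>\gamma$, and dominated convergence identifies the weight. We have $c>0$ because the sections are bounded. Contact sets of $w$ are compact, since $w$ is superlinear. If one of them meets the complement of $\ker A$, it has an extreme point there. Theorem \ref{thm:A} gives the last claim.
\end{proof}

The \emph{rank} of a blow-down is the rank $k$ of $A$. After a linear change of variables, its weight is $|y'|^{-\gamma}$, and the approximating weights are $c_i(\epsilon_i^2+|A_iy|^2)^{-\gamma/2}$ with $A_i$ diagonal.

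\subsection{Homogeneous limits}

For $S\subset\R^k$ comparable to an ellipsoid centered at the origin, let
\[
\mathcal I(S)=|S|^{\frac\gamma k-1}\int_S|y'|^{-\gamma}dy' .
\]
This quantity is invariant under dilations, and it is bounded above by rearrangement. If $|S|=1$ and the eccentricity of $S$ tends to infinity, then $|S\cap B_R|\to0$ for each $R$, so $\mathcal I(S)\to0$. Thus a positive lower bound on $\mathcal I(S)$ makes $S$ comparable to a ball.

\begin{lemma}\label{lem:homog}
Let $\varphi$ be an entire convex function on $\R^k$, $k>\gamma$, with bounded sections and weight $|y|^{-\gamma}$, satisfying \eqref{eq:dual}. Then $\varphi(t_j^ay)/t_j\to\phi$ for some $t_j\to0$.
\end{lemma}

\begin{proof}
We use the formula of Collins--Tong \cite{CT}, and derive it here because our weight is unbounded. The function $\varphi$ is smooth away from $0$. Put $H=D^2\varphi$, $x=D\varphi$ and $\psi=x\cdot y$. Lemma \ref{lem:sections} gives $\psi\simeq\varphi$. Fix a smooth $\eta$ with $\eta=1$ on $[0,1]$, $\eta'<0$ on $(1,2)$ and $\eta=0$ on $[2,\infty)$. Let
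\[
\Theta(t)=\int\eta(\psi/t)\,d\mu,\qquad\omega=-\eta'(\psi/t)/t .
\]
Since $d\mu=|y|^{-\gamma}dy=dx$, the divergence theorem in $y$ and in $x$ gives
\[
(k-\gamma)\Theta=\int\omega\,(\psi+|y|_H^2)\,d\mu,\qquad k\Theta=\int\omega\,(\psi+|x|^2_{H^{-1}})\,d\mu .
\]
Also $t\Theta'=\int\omega\psi\,d\mu$ and $k-\gamma=k(d-1)$. Therefore
\begin{equation}\label{eq:CT}
t\Theta'-a(k-\gamma)\Theta=-a^2\int\omega\,|Hy-(d-1)x|^2_{H^{-1}}\,d\mu .
\end{equation}

By Lemma \ref{lem:sections}, $t^{-a(k-\gamma)}\Theta(t)\simeq\mathcal I(S_t)^a\le C$. So this nonincreasing quantity has a finite positive limit as $t\to0$. It follows that $S_t$ is comparable to $B_{t^a}$ for $t\le1$. Hence $\varphi(t^ay)/t$ subconverges as $t\to0$, smoothly away from $0$, to a solution $\varphi_0$. By Fatou's lemma the right side of \eqref{eq:CT} vanishes for $\varphi_0$ and all $t$. Thus $\varphi_0$ is homogeneous of degree $d$.

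If $k=1$, integration gives $\varphi_0=\phi$. Let $k\ge2$. The dual $u_0$ of $\varphi_0$ is homogeneous of degree $p=d/(d-1)$. On $\{u_0=1\}$ we have
\[
|Du_0|^\gamma=\det D^2u_0=\tfrac{p-1}p\,K|Du_0|^{k+1},\qquad |Du_0|=p/\la x,\nu\ra .
\]
So $K^{1/(k+1-\gamma)}=c\la x,\nu\ra$. By Theorem \ref{thm:B}, $\varphi_0$ is radial, and hence $\varphi_0=\phi$.
\end{proof}

\section{Entropy and splitting of blow-downs}\label{sec:entropy}

The goal of this section is the following result.

\begin{theorem}[Splitting]\label{thm:split}
Let $v$ be the dual of a doubling translator. If $v$ has a blow-down of rank $k$, then the model $V$ of rank $k$ is a blow-down of $v$.
\end{theorem}

For $k=n$ this is Lemma \ref{lem:homog}. So we fix $\gamma<k<n$.

\subsection{The monotonicity formula}

In this subsection, $v$ is any rescaling of the dual of a doubling translator, $f$ is its weight, and $u=v^*$. For $\lambda>0$ define
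\[
\bar u(x'')=-\frac1a\log\int_{\R^k}e^{-a\lambda u(x',x'')}dx',\qquad Z=-2\log\int_{\R^m}e^{-\bar u/2}dx'',
\]
and put $\Phi=a\lambda u-(a-\frac12)\bar u$. Let $\E$ denote the expectation for the probability measure $e^{Z/2-\Phi}dx$. Its $x''$-marginal is proportional to $e^{-\bar u/2}$. Its conditional measure on each slice $\{x''=\text{const}\}$ is proportional to $e^{-a\lambda u}$.

\begin{definition}
The \emph{entropy} is
\[
\mathcal S(\lambda)=\lambda\,\E u-Z+(n-\gamma)\log\lambda .
\]
Let $M(x)$ be the $m\times m$ block $D^2_{y''}v$, evaluated at $y=Du(x)$. Sample $x''$, then sample two independent points of its slice, and let $M_1,M_2$ be the values of $M$ at these points. The \emph{dissipation} is
\[
\mathcal D(\lambda)=\tfrac12\,\E\tr\big(M_1^{-1}M_2+M_2^{-1}M_1-2I\big).
\]
\end{definition}

The integrand in $\mathcal D$ is nonnegative, and it vanishes only if $M_1=M_2$.

\begin{theorem}[Monotonicity]\label{thm:mono}
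We have $\lambda\mathcal S'(\lambda)\ge(a-\frac12)\mathcal D(\lambda)-\mathcal E(\lambda)$, where
\[
\mathcal E=a\,\E[\gamma+y\cdot D\log f]-(a-\tfrac12)\lambda^{-1}\E[D\bar u\cdot D_{y''}\log f],\qquad y=Du(x).
\]
\end{theorem}

The error $\mathcal E$ vanishes formally for $f=|y'|^{-\gamma}$. The coefficient $a-\frac12$ is positive exactly because the power $\alpha$ is super-affine-critical.

\begin{proof}
Replacing $u$ by $\lambda u$, we may compute at $\lambda=1$.

By Lemma \ref{lem:sections}, $u$ lies between $c|x|-C$ and a polynomial, and so does $\bar u$ as a function of $x''$. Integrating over a small ball around $x'$ gives $\bar u(x'')\le u(x)+C\log(2+|x|)$. Hence
\begin{equation}\label{eq:decay}
\Phi\ge\tfrac12u-C\log(2+|x|).
\end{equation}
Moreover, conditional expectations of polynomially bounded functions are polynomially bounded. With \eqref{eq:poly}, these facts justify all the differentiations and integrations by parts below.

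We write $\E'$, $\Var'$, $\Cov'$ for the operations conditioned on $x''$, and put $e(x'')=\E'u$. Differentiation in $\lambda$ gives $Z'=\E u$ and $-Z''=a\,\E\Var'u+\frac12\Var e$. Thus
\begin{equation}\label{eq:Sprime}
\mathcal S'(1)=n-\gamma-a\,\E\Var'u-\tfrac12\Var e .
\end{equation}

\emph{Step 1: a variance inequality.} Let $\varphi$ be a function on $\R^j$ with $D^2\varphi>0$, and let $b>0$. For the probability measure proportional to $e^{-b\varphi}$ and any $s\in\R$,
\begin{equation}\label{eq:BL}
b\Var h\le\E|Dh-sD\varphi|^2_{(D^2\varphi)^{-1}}+js^2/b .
\end{equation}
For $s=0$ this is the Brascamp--Lieb inequality \cite{BL}. For general $s$ it is a dimensional refinement, as in \cite{Ng,BGG}. To obtain it, apply the case $s=0$ to $h-s\,x\cdot D\varphi$ and expand, using the identities $b\Cov(h,x\cdot D\varphi)=\E[x\cdot Dh]$ and $b\,\E[x\cdot D\varphi]=j$.

\emph{Step 2: the slices.} Let $H=D^2v=(D^2u)^{-1}$ and $G=D^2_{x'}u$, and let $N$ be the $m\times k$ mixed block of $D^2u$. Then $M^{-1}=D^2_{x''}u-NG^{-1}N^T$. Put
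\[
\bar y=D\bar u=\E'y'',\qquad\xi=D\Phi=\big(ay',\,ay''-(a-\tfrac12)\bar y\big),\qquad\zeta=\xi''-aNG^{-1}y' .
\]
Block inversion gives
\begin{equation}\label{eq:block}
|\xi|_H^2=a^2|y'|^2_{G^{-1}}+|\zeta|_M^2 .
\end{equation}
By differentiation in $x''$, and by the definition of $\zeta$,
\begin{equation}\label{eq:three}
\begin{gathered}
D^2\bar u=\E'D^2_{x''}u-a\Cov'(y'',y''),\qquad De=\bar y-a\Cov'(u,y''),\\
a\,\E'[NG^{-1}y']=\tfrac12\bar y-\E'\zeta .
\end{gathered}
\end{equation}

Fix $x''$ and $\theta\in\R^m$. Applying \eqref{eq:BL} on the slice with $h=\theta\cdot y''$ and $s=0$ gives $D^2\bar u\ge\E'M^{-1}>0$. Consequently,
\begin{equation}\label{eq:trace}
\E\tr(D^2\bar u\,M)\ge\E\tr(\E'M^{-1}\,\E'M)=m+\mathcal D .
\end{equation}
Now apply \eqref{eq:BL} on the slice with $h=u+\theta\cdot y''$ and $s=1-a$:
\[
a\Var'(u+\theta\cdot y'')\le\E'|ay'+N^T\theta|^2_{G^{-1}}+k(1-a)^2/a .
\]
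Expand both sides and insert \eqref{eq:three}. With $q=De-\frac12\bar y$, we get
\[
a\Var'u\le\E'\big[a^2|y'|^2_{G^{-1}}-2\theta\cdot\zeta-|\theta|^2_{M^{-1}}\big]+|\theta|^2_{D^2\bar u}+2\theta\cdot q+k(1-a)^2/a .
\]
We have $-2\theta\cdot\zeta-|\theta|^2_{M^{-1}}\le|\zeta|_M^2$, so the bracket is at most $|\xi|_H^2$ by \eqref{eq:block}. The choice $\theta=-(D^2\bar u)^{-1}q$ yields
\begin{equation}\label{eq:innerstep}
a\Var'u+|q|^2_{(D^2\bar u)^{-1}}\le\E'|\xi|_H^2+k(1-a)^2/a .
\end{equation}

\emph{Step 3: the marginal.} Inequality \eqref{eq:BL} with $\varphi=\bar u$, $h=e$ and $b=s=\frac12$ reads
\[
\tfrac12\Var e\le\E|q|^2_{(D^2\bar u)^{-1}}+\tfrac m2 .
\]
Since $k(1-a)/a=k-\gamma$, combining this with \eqref{eq:innerstep} gives
\begin{equation}\label{eq:outerstep}
a\,\E\Var'u+\tfrac12\Var e\le\E|\xi|_H^2+(1-a)(k-\gamma)+\tfrac m2 .
\end{equation}

\emph{Step 4: the equation.} In the variable $y$, the measure is $e^{Z/2-\Phi}f\,dy$, and $D_y\Phi=H\xi$. Integrating $\operatorname{div}_y(\xi e^{-\Phi}f)$ over $\R^n$ gives
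\[
\E|\xi|_H^2=\E[\operatorname{div}_y\xi+\xi\cdot D\log f]=a(n-\gamma)-(a-\tfrac12)\,\E\tr(D^2\bar u\,M)+\mathcal E .
\]
By \eqref{eq:trace}, the right side is at most $a(k-\gamma)+\frac m2-(a-\frac12)\mathcal D+\mathcal E$. So the left side of \eqref{eq:outerstep} is at most $n-\gamma-(a-\frac12)\mathcal D+\mathcal E$. The theorem follows from \eqref{eq:Sprime}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:split}}

Let $w$ be a blow-down with weight $|y'|^{-\gamma}$. Let $v_i\to w$ be rescalings of $v$ with weights $f_i=c_i(\epsilon_i^2+|A_iy|^2)^{-\gamma/2}$, where $A_i$ is diagonal. We write $\mathcal S_i,\mathcal D_i,\mathcal E_i$ for the quantities attached to $v_i$. The entropy $\mathcal S$ of $w$ is also defined, since it involves no derivatives.

\emph{Step 1: passage to the limit.} The growth bounds of Lemma \ref{lem:sections} and \eqref{eq:decay} are uniform in $i$, for $\lambda$ in a compact subset of $(0,\infty)$. So $\mathcal S_i\to\mathcal S$. For the same reason $e^{-\Phi}(1+|D\bar u|)\le Ce^{-c|y|^c}$, uniformly in $i$.

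We have $f_i\le C|y'|^{-\gamma}$, and $\gamma f_i+y\cdot Df_i$ lies between $0$ and $\gamma f_i$ and tends to $0$ almost everywhere. For $j>k$, the weight $f_i$ is even in $y_j$ and decreasing in $|y_j|$. Hence
\[
\int_{[-R,R]^n}|\partial_jf_i|=2\int_{[-R,R]^{n-1}}\big(f_i|_{y_j=0}-f_i|_{y_j=R}\big).
\]
This is at most $CR^n$ for $R\ge1$, and it tends to $0$ for each $R$. Therefore $\mathcal E_i\to0$ locally uniformly in $\lambda$. Theorem \ref{thm:mono} gives
\begin{equation}\label{eq:integrated}
(a-\tfrac12)\limsup_{i\to\infty}\int_{\lambda_1}^{\lambda_2}\mathcal D_i\,\frac{d\lambda}\lambda\le\mathcal S(\lambda_2)-\mathcal S(\lambda_1)\qquad(\lambda_1<\lambda_2).
\end{equation}

\emph{Step 2: the entropy is bounded above.} Choose a linear map $R$ that preserves $\{y'=0\}$ and such that $RB_1$ is comparable to $S_t$. Let $R''$ be its restriction to $\{y'=0\}$, and let $R'$ be the map it induces on $y'$. The entropy of $w(Ry)/t$ at $\lambda=1$ is bounded, by Lemma \ref{lem:sections}. Changing variables, and using $dk+2m-(n-\gamma)=n$, we find
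\[
\mathcal S(1/t)=n\log t-d\log|\det R'|-2\log|\det R''|+O(1).
\]
Let $S_t'$ be the projection of $S_t$ to $\R^k$. Then
\[
|S_t'|\simeq|\det R'|,\qquad t^n\simeq\mu(S_t)|S_t|\simeq|\det R'||\det R''|^2\int_{S_t'}|y'|^{-\gamma}dy' .
\]
It follows that
\[
\mathcal S(1/t)=\log\mathcal I(S_t')+O(1).
\]
By \eqref{eq:integrated}, $\mathcal S$ is nondecreasing. So it has a finite limit as $\lambda\to\infty$, and $S_t'$ is comparable to a ball for all $t\le1$.

\emph{Step 3: a blow-down without dissipation.} Take $t_j\to0$. By Step 2, the maps $R_j$ for $t=t_j$ can be chosen so that $R_j'$ is scalar and $w(R_jy)/t_j$ has weight $|y'|^{-\gamma}$. A subsequence converges to a blow-down $\hat w$ with this weight.

Such a rescaling does not change the dissipation, except that $\lambda$ is multiplied by $t_j$. So by \eqref{eq:integrated} we can choose $i_j$ so large that the functions $v_{i_j}(R_jy)/t_j$ have three properties:
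\begin{itemize}
\item they converge to $\hat w$;
\item their weights converge smoothly on $\{y'\ne0\}$;
\item their dissipations satisfy $\int_1^2\mathcal D\,d\lambda\to0$.
\end{itemize}
By Theorem \ref{thm:A}, their duals converge smoothly on $\Omega=D\hat w(\{y'\ne0\})$, which is an open set of full measure. The densities in the definition of $\mathcal D$ converge to positive limits. By Fatou's lemma and continuity, the matrix $M$ of $\hat w$ takes the same value at any two points of $\Omega$ with the same $x''$.

\emph{Step 4: splitting.} Consider the partial Legendre transform
\[
W(y',x'')=\sup_{y''}\big(x''\cdot y''-\hat w(y',y'')\big).
\]
It is finite, concave in $y'$ and convex in $x''$. For $y'\ne0$ it is smooth, and
\[
D^2_{x''}W=M^{-1},\qquad\det(-D^2_{y'}W)=|y'|^{-\gamma}\det D^2_{x''}W .
\]
By Step 3, $D^2_{x''}W$ does not depend on $y'$. Hence
\[
W=P(x'')+x''\cdot\sigma(y')-\varphi(y'),
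\]
first for $y'\ne0$, and then everywhere by continuity. Since $W$ is concave in $y'$ for every $x''\in\R^m$, the map $\sigma$ is affine. The equation becomes $|y'|^\gamma\det D^2\varphi(y')=\det D^2P(x'')$, so both sides are constant. By the J\"orgens--Calabi--Pogorelov theorem, $P$ is a quadratic polynomial.

Recall that $\hat w\ge0=\hat w(0)$. After a linear change of variables, we obtain
\[
\hat w=\varphi(y')+\tfrac12|y''|^2,
\]
where $\varphi$ has weight $|y'|^{-\gamma}$ and satisfies \eqref{eq:dual}. By Lemma \ref{lem:homog}, $\hat w(t^ay',t^{1/2}y'')/t\to V$ along a sequence $t\to0$. So $V$ is a blow-down of $v$. \qed

\section{Dynamics around the model}\label{sec:linear}

Fix $k\in(\gamma,n]$. In this section all weights have the form
\begin{equation}\label{eq:weights}
g=(\epsilon^2+|y'|^2+|\Gamma y''|^2)^{-\gamma/2},\qquad\kappa(g):=\epsilon+|\Gamma|,
\end{equation}
where $\epsilon\ge0$ and $\Gamma$ is an $m\times m$ matrix. If $w$ has weight $g$, then $w_t(y)=w(t^ay',t^{1/2}y'')/t$ has a weight $g_t$ of the same form, with $(\epsilon,\Gamma)$ replaced by $(t^{-a}\epsilon,t^{1/2-a}\Gamma)$. Note that $V_t=V$. We put
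\[
\|z\|_t=t^{-1}\inf_{\ell\text{ affine}}\ \sup_{\{V<t\}}|z-\ell| .
\]

\begin{proposition}[Stability]\label{prop:stab}
There are $\e_0\in(0,1)$, $\delta\in(0,1-a)$ and $C$, depending only on $n$ and $\gamma$, with the following property. Let $w$ have weight $g$ in $\{V<h\}$, where $h\ge1$ and $\kappa(g)\le\e_0$. If $\|w-V\|_h\le\e\le\e_0$, then for some affine function $\ell$,
\[
|w-V-\ell|\le C\e(1+V)+C(1+V)^{1-\delta}\qquad\text{in }\{V<h\}.
\]
\end{proposition}

\begin{proposition}[Uniqueness]\label{prop:uniq}
Let $w$ and $\tilde w$ be entire convex functions with the same weight $g$. If both equal $V+O((1+V)^{1-\delta})$ for some $\delta>0$, then $w-\tilde w$ is affine.
\end{proposition}

Both follow from an analysis of the linearized equation.

\subsection{Jacobi fields}

Let $\mathcal L=V^{ij}\partial_{ij}=\phi^{ij}\partial_{ij}+\Delta_{y''}$. A \emph{Jacobi field} is a bounded function $z$ on $\{V<1\}$ that is smooth for $y'\ne0$ and satisfies
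\begin{equation}\label{eq:weak}
\int z\,\mathcal L\zeta\,|y'|^{-\gamma}dy=0\qquad\text{for all }\zeta\in C_c^\infty(\{V<1\}).
\end{equation}

\begin{lemma}\label{lem:jacobi}
A Jacobi field $z$ with $|z|\le1$ extends continuously across $\{y'=0\}$. There are an affine function $\ell$ and a symmetric matrix $E$, both bounded by $C$, such that
\[
\Big|z-\ell-\tfrac12\la Ey'',y''\ra+\frac{\tr E}k\,\phi\Big|\le CV^{1+\sigma}\qquad\text{in }\{V<\tfrac12\}.
\]
Here $\sigma>0$ and $C$ depend only on $n$ and $\gamma$.
\end{lemma}

\begin{proof}
\emph{Step 1: functions of $y'$.} Let $r=|y'|$. Suppose that $h$ is bounded near $0\in\R^k$ and solves $\phi^{ij}h_{ij}=\rho$ in the sense of \eqref{eq:weak}, with $\rho$ bounded. We claim that, for some affine $\ell$,
\begin{equation}\label{eq:exp1}
h=\ell+O(r^d),\qquad Dh=D\ell+O(r^{d-1}).
\end{equation}
If moreover $\rho=\rho_0+O(r)$, we claim that for a fixed small $\tau>0$,
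\begin{equation}\label{eq:exp2}
h=\ell+\frac{\rho_0}k\,\phi+O(r^{d+\tau}).
\end{equation}
The constants depend only on the bounds for the data.

For $k=1$ the equation is $h''=\rho\,r^{-\gamma}$ in the sense of distributions, and the claims follow by integration. For $k\ge2$,
\[
\phi^{ij}\partial_{ij}=c\,r^{-d}\Big(\frac{r^2\partial_r^2}{d-1}+(k-1)r\partial_r+\Delta_{\mathbb S^{k-1}}\Big).
\]
The operator in parentheses is elliptic and translation invariant in $\log r$. On spherical harmonics of degree $l$, its indicial roots $\nu$ solve
\[
\frac{\nu(\nu-1)}{d-1}+(k-1)\nu=l(l+k-2).
\]
For $l=0$ the roots are $0$ and $\nu_*=d-(k-\gamma)<1$. For $l\ge1$ one root is negative. The other equals $1$ if $l=1$. It exceeds $d$ if $l\ge2$, because the left side equals $kd<2k$ at $\nu=d$. So there is no root in $(1,d+\tau]$ if $\tau$ is small.

By the standard weighted estimates on a cylinder, a right side $O(1)$ has a particular solution $O(r^d)$, and a right side $O(r)$ has one that is $O(r^{d+\tau})$. The corresponding gradient bounds hold as well. What remains is a bounded solution of the homogeneous equation, so it is a sum of modes with $\nu\ge0$. Testing with radial functions equal to $1$ near the origin shows that the flux of $h$ through $\partial B_r$ tends to $0$ with $r$. This excludes the mode $r^{\nu_*}$, whose flux is a nonzero constant. Since $\phi^{ij}\phi_{ij}=k$, the claims follow.

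\emph{Step 2: derivatives in $y''$.} Mollify $z$ in $y''$. Step 1 applies for each fixed $y''$, with $\rho=-\Delta_{y''}z$. So $z$ and its $y''$-derivatives are $C^1$.

Let $\eta$ be a cutoff that is a smooth function of $V$. Then $\mathcal L\eta$ and $V^{ij}\eta_i\eta_j$ are bounded. Bernstein's computation shows that $F=\eta^2|D_{y''}z|^2+Cz^2$ satisfies $\mathcal LF\ge0$ for $y'\ne0$, if $C$ is large. The operator $|y'|^{-\gamma}\mathcal L$ is in divergence form. If $k\ge2$, the flux of $F$ through $\{|y'|=r\}$ is $O(r^{(k-1)(d-1)})$. If $k=1$, the fluxes from the two sides cancel in the limit, as $F\in C^1$. So we may test with $(F-\max_{\partial}F)_+$, and the maximum principle holds for $F$.

This bounds $D_{y''}z$ in the interior, independently of the mollification. Since $D_{y''}z$ again satisfies \eqref{eq:weak}, all $y''$-derivatives of the original $z$ are bounded in the interior. By Step 1, $z$ is continuous.

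\emph{Step 3: expansion.} Write
\[
z=z_0(y')+z_1(y')\cdot y''+\tfrac12\la z_2(y')y'',y''\ra+O(|y''|^3).
\]
By \eqref{eq:exp1}, $z_1=z_1(0)+O(r)$ and $z_2=E+O(r)$, where $E=z_2(0)$. Since $\phi^{ij}(z_0)_{ij}=-\tr z_2$, we can apply \eqref{eq:exp2} to $z_0$. The total error is
\[
O\big(r^{d+\tau}+r|y''|+|y''|^3\big)=O\big(V^{1+a\tau}+V^{a+1/2}+V^{3/2}\big),
\]
and each exponent exceeds $1$.
\end{proof}

For $s=\min\{1,\frac{k-\gamma}2\}$ and $\kappa(g)\le1$ we have
\begin{equation}\label{eq:L1}
\int_{\{V<1\}}\big|g-|y'|^{-\gamma}\big|\le C\kappa(g)^s\int_{\{V<1\}}|y'|^{-\gamma-s}\le C\kappa(g)^s .
\end{equation}
We fix $\delta_0=s/(2n)$.

\begin{lemma}[Linearization]\label{lem:linear}
Let $w_i,\tilde w_i\to V$ uniformly in $\{V<1\}$, with weights $g_i,\tilde g_i$ and $\kappa(g_i)\to0$. Suppose that $|w_i-\tilde w_i|\le\e_i\to0$. Suppose also that either $\tilde g_i=g_i$, or $\tilde g_i=|y'|^{-\gamma}$ and $\kappa(g_i)^{\delta_0}\le\e_i$. Then a subsequence of $z_i=(w_i-\tilde w_i)/\e_i$ converges locally uniformly in $\{V<1\}$ to a Jacobi field.
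\end{lemma}

\begin{proof}
In both cases $\|g_i-\tilde g_i\|_{L^1}=o(\e_i^n)$, and $g_i-\tilde g_i=o(\e_i)$ smoothly on compact subsets of $\{y'\ne0\}$. On such sets $w_i,\tilde w_i\to V$ smoothly, by Theorem \ref{thm:A}. So Schauder estimates give a subsequence with $z_i\to z$ smoothly there.

For $\zeta\in C_c^\infty$ we have
\[
\int z_i\,\zeta_{jl}\,d\mathbf a_i^{jl}=\e_i^{-1}\int\zeta\,(g_i-\tilde g_i),\qquad\mathbf a_i=\int_0^1\cof D^2\big(tw_i+(1-t)\tilde w_i\big)\,dt .
\]
For smooth functions this holds because cofactor matrices are divergence free. In general it follows by mollification, with $\mathbf a_i$ a nonnegative matrix of mixed Monge--Amp\`ere measures. These measures converge weakly to $\cof D^2V\,dy$. The limit gives no mass to $\{y'=0\}$, since $\phi\in C^1$. As $|z_i|\le1$, we obtain \eqref{eq:weak}. So $z$ is a Jacobi field, and it is continuous by Lemma \ref{lem:jacobi}.

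It remains to show that $z_i(y_i)\to z(y_0)$ whenever $y_i\to y_0$ and $y_0'=0$. Fix $\eta>0$, and a small closed ball $\mathcal B$ centered at $y_0$ on which $z\le z(y_0)+\eta$. Let $\ell$ be the tangent plane of $V$ at $y_0$, and choose $N$ with $N(V-\ell)\ge3$ on $\partial\mathcal B$. Let $D=\mathcal B\cap\{|y'|<r\}$. Let $\chi_i$ and $\hat\chi_i$ be the convex functions on $\mathcal B$ that vanish on $\partial\mathcal B$ and have weights $\tilde g_i1_D$ and $|g_i-\tilde g_i|$. By Alexandrov's maximum principle,
\[
|\chi_i|\le Cr^{(k-\gamma)/n},\qquad|\hat\chi_i|=o(\e_i).
\]
By Minkowski's determinant inequality, in $D$ the measure of $w_i+\hat\chi_i+N\e_i\chi_i$ is at least $(1+N\e_i)^n\tilde g_i\,dy$. This is the measure of $\tilde w_i+N\e_i(\tilde w_i-\ell)$. The comparison principle in $D$ gives
\[
z_i(y_i)\le\sup_{\partial D}\big(z_i-N(\tilde w_i-\ell)\big)+CNr^{(k-\gamma)/n}+o(1).
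\]
On $\partial\mathcal B$, the function under the supremum is at most $-1\le z(y_0)$ for large $i$. On $\{|y'|=r\}$ it is at most $z(y_0)+\eta+o(1)$. Letting $i\to\infty$, then $r\to0$, and then $\eta\to0$, we get $\limsup z_i(y_i)\le z(y_0)$. Exchanging $w_i$ and $\tilde w_i$ gives the opposite bound.
\end{proof}

\subsection{Proofs of Propositions \ref{prop:stab} and \ref{prop:uniq}}

For $B>0$ we write $V_B=(\det B)^{-1/k}\phi+\frac12\la By'',y''\ra$.

\begin{proof}[Proof of Proposition \ref{prop:stab}]
We first claim that there are $\theta\in(0,1)$, $\e_1>0$ and $C$ with the following property. If $\|w-V\|_1\le\e\le\e_1$ and $\kappa(g)^{\delta_0}\le\e$, then there are $B$ and an affine $\ell$ with
\begin{equation}\label{eq:step}
|B-I|\le C\e,\qquad|w-V_B-\ell|\le\tfrac12\theta\e\quad\text{in }\{V_B<\theta\}.
\end{equation}
Otherwise, take counterexamples $w_i$ with $\e_i\to0$, subtract affine functions, and apply Lemma \ref{lem:linear} with $\tilde w_i=V$. Let $E$ be given by Lemma \ref{lem:jacobi} for the limit, and put $B_i=I+\e_iE$. Then
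\[
V_{B_i}=V+\e_i\Big(\tfrac12\la Ey'',y''\ra-\frac{\tr E}k\,\phi\Big)+O(\e_i^2).
\]
So, modulo an affine function, $|w_i-V_{B_i}|\le\e_i(C\theta^{1+\sigma}+o(1))$ in $\{V_{B_i}<\theta\}$. This is a contradiction if $\theta$ was fixed with $C\theta^\sigma<\frac14$.

The map $(y',y'')\mapsto((\det B)^{a/k}y',B^{-1/2}y'')$ transforms $V_B$ into $V$ and preserves the class \eqref{eq:weights}. It changes $\kappa$ by a bounded factor as long as $|B-I|\le\frac12$. So we can iterate \eqref{eq:step} at the levels $t_j=\theta^jh\ge1$, with
\[
\e^{(j)}=2^{-j}\e+\big(C\e_0t_j^{1/2-a}\big)^{\delta_0}
\]
in place of $\e$. Indeed, $\e^{(j+1)}\ge\e^{(j)}/2$, and
\[
\sum_{i\le j}\e^{(i)}\le C\Big(\e+\big(\e_0t_j^{1/2-a}\big)^{\delta_0}\Big).
\]
This sum bounds the distance from the $j$-th matrix to $I$, and it is small if $\e_0$ is small. We conclude that, for a small $\delta\in(0,1-a)$,
\[
\|w-V\|_t\le C(\e+t^{-\delta})\qquad\text{for }1\le t\le h .
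\]

The optimal affine functions at the levels $t$ and $2t$ differ by at most $Ct(\e+t^{-\delta})$ on $\{V<t\}$. On $\{V<t'\}$, with $t'\ge t$, this bound grows by a factor of at most $C(t'/t)^a$. Summing over dyadic $t$ proves the proposition, with $\ell$ the optimal function at level $1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:uniq}]
We may assume $\delta<1$. We have $w_t,\tilde w_t\to V$ and $\kappa(g_t)\to0$ as $t\to\infty$. By Lemma \ref{lem:jacobi}, a Jacobi field with $|z|\le1$ satisfies $\|z\|_\theta\le C$ for all $\theta<\frac12$. Fix $\theta$ with $\theta^{-\delta/2}>2C$. Arguing by contradiction with Lemma \ref{lem:linear}, we get
\[
\|w-\tilde w\|_{\theta t}\le\theta^{-\delta/2}\|w-\tilde w\|_t\qquad\text{for all large }t .
\]
Hence, for large $t$, we have $\|w-\tilde w\|_t\le C\theta^{-j\delta/2}(\theta^{-j}t)^{-\delta}\to0$ as $j\to\infty$.
\end{proof}

\section{Proofs of Theorems \ref{thm:exist} and \ref{thm:class}}\label{sec:proofs}

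Let $Q\in\mathcal Q$ and $t>0$. In the coordinates of $Q$, define
\[
L=t^a(\det B)^{a/k},\qquad T_{Q,t}(y',y'')=(Ly',\,t^{1/2}B^{-1/2}y''),\qquad v^{Q,t}=\frac{v\circ T_{Q,t}}t .
\]
This rescaling takes $V_Q$ to $V$, and $(v^{Q,t})_s=v^{Q,ts}$. It takes the weight $f$ to a weight \eqref{eq:weights} with
\[
\epsilon=1/L,\qquad\Gamma=t^{1/2}B^{-1/2}/L .
\]
The corresponding number $\kappa(Q,t)=\epsilon+|\Gamma|$ decreases strictly from $\infty$ to $0$ as $t$ increases. We define $\tau(Q)$ by $\kappa(Q,\tau(Q))=\e_0$.

\begin{lemma}\label{lem:vQ}
For each $Q\in\mathcal Q$ there is exactly one entire solution $v_Q$ of $\det D^2v=f$ with
\begin{equation}\label{eq:asym}
v_Q(0)=\min v_Q=0,\qquad v_Q=V_Q+O\big((1+V_Q)^{1-\delta}\big).
\end{equation}
\end{lemma}

\begin{proof}
Let $g$ be the weight associated with $(Q,\tau(Q))$. Let $w^h$ be the convex function on $\{V<h\}$ with weight $g$ and boundary value $h$. By the comparison principle, Alexandrov's maximum principle and \eqref{eq:L1},
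\[
\|w^h-V\|_h\le C\kappa(g_h)^{s/n}\to0\qquad\text{as }h\to\infty .
\]
By Proposition \ref{prop:stab}, after subtracting affine functions, a subsequence converges to an entire $w=V+O((1+V)^{1-\delta})$ with weight $g$. Undo the rescaling and subtract the tangent plane at $0$. Affine functions are $O((1+V)^a)$, so \eqref{eq:asym} holds. Uniqueness follows from Proposition \ref{prop:uniq}.
\end{proof}

We let $\Sigma_Q$ be the graph of $v_Q^*$. In the next definition and lemmas, $v_i$ are duals of translators that satisfy \eqref{eq:dual} with a common $\Lambda$.

\begin{definition}
A sequence $Q_i\in\mathcal Q$ of constant rank is \emph{adapted} to $v_i$ if there are $t_i>0$ with $\kappa(Q_i,t_i)\to0$ and $\|v_i^{Q_i,t_i}-V\|_1\to0$.
\end{definition}

\begin{lemma}\label{lem:convert}
Suppose that $v_i(T_iy)/t_i\to V$ and $|T_i|\to\infty$. Then, along a subsequence, there is an adapted sequence $Q_i$ with $\ker Q_i=T_i\R^k$. If $T_i\R^k\perp T_i\R^m$, we can take $Q_i(T_iy)=\frac12t_i|y''|^2$.
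\end{lemma}

\begin{proof}
Since $V$ has weight $|y'|^{-\gamma}$, Lemma \ref{lem:limit} gives $|T_iy|/|T_i|\to|y'|$ and $c_i\to1$. So there are linear maps $R_i\to I$ such that $T_iR_i$ maps $\R^k$ conformally onto $T_i\R^k$, and maps $\R^m$ onto the orthogonal complement. If $T_i\R^k\perp T_i\R^m$, we can take $R_i=I$ on $\R^m$.

Define $Q_i$ by $Q_i(T_iR_iy)=\frac12t_i|y''|^2$. Because $c_i\to1$, the conformal factor of $T_iR_i$ on $\R^k$ is $(1+o(1))L$, where $L$ is the number attached to $(Q_i,t_i)$. Thus $T_iR_i$ agrees with $T_{Q_i,t_i}$, up to a map tending to $I$ and an orthogonal map preserving $V$. Finally, $\kappa(Q_i,t_i)\to0$, since $|T_i|\to\infty$ and $T_i/|T_i|\to0$ on $\R^m$.
\end{proof}

\begin{lemma}\label{lem:descend}
Let $Q_i$ be adapted to $v_i$, and let $\tau_i=\tau(Q_i)$.
\begin{enumerate}[(a)]
\item Along a subsequence, $v_i^{Q_i,\tau_i}\to w$, where $w=V+O((1+V)^{1-\delta})$ and $w$ has a weight \eqref{eq:weights} with $\kappa=\e_0$.
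\item Suppose that $\tau_i$ is bounded above and that $v_i$ converges to the dual $v$ of a doubling translator. Then $Q_i$ subconverges to some $Q\in\mathcal Q$, and $v=v_Q$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Since $\kappa(Q_i,t_i)\to0$, we have $t_i/\tau_i\to\infty$. Apply Proposition \ref{prop:stab} to $w_i=v_i^{Q_i,\tau_i}$, with $h=t_i/\tau_i$ and $\e\to0$. The affine functions it provides are bounded, because $w_i\ge0=w_i(0)$. So we can pass to the limit.

(b) Put $T_i=T_{Q_i,\tau_i}$, so that $v_i\circ T_i=\tau_iw_i$ and $|T_i|\ge1/\e_0$. If $\tau_i\to0$ along a subsequence, then $T_iB_1\subset\{v_i<C\tau_i\}$ shrinks to a point, a contradiction. So we may assume $\tau_i\to\tau>0$. Both $v$ and $w$ are finite and have bounded sections. Therefore $T_i$ and $T_i^{-1}$ are bounded, and $Q_i$ subconverges to a form $Q$ of the same rank. By (a), $v$ satisfies \eqref{eq:asym}.
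\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:class}]
By Lemma \ref{lem:sections}(b), it suffices to consider a doubling translator. Translate it so that its dual $v$ satisfies \eqref{eq:dual}. Let $k$ be the largest rank of a blow-down of $v$. By Theorem \ref{thm:split} and Lemma \ref{lem:convert}, there are forms $Q_i$ with $k$-dimensional kernels that are adapted to the constant sequence $v$.

Suppose that $\tau(Q_i)\to\infty$ along a subsequence. Then the limit $w$ in Lemma \ref{lem:descend}(a) is a blow-down of $v$. The sections of $v$ exhaust $\R^n$, so $L\to\infty$, and the weight of $w$ has $\epsilon=0$. As $\kappa=\e_0$, we must have $k<n$ and $\Gamma\ne0$. Then $w$ has rank greater than $k$, a contradiction.

So $\tau(Q_i)$ is bounded above, and $v=v_Q$ by Lemma \ref{lem:descend}(b). The form is unique, since \eqref{eq:asym} gives $\lambda^{-2}v(\lambda y)\to Q(y)$ as $\lambda\to\infty$.
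\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:exist}]
Let $u=v_Q^*$. By \eqref{eq:asym}, the suprema that define $u(x)$ and $U_Q(x)$ are attained where $V_Q(y)\le C(1+U_Q(x))$. Hence $|u-U_Q|\le C(1+U_Q)^{1-\delta}$.

Now let $u$ be the height function of any translator with $u/U_Q\to1$. Then $u$ is finite and superlinear, so $v$ is finite. Hence $v$ and $u$ are smooth, with positive Hessians. After moving the tip to the origin, we have $u\simeq|x|^2$ near $0$ and $u\simeq U_Q$ near infinity. So the translator is doubling. By Theorem \ref{thm:class} it is a translate of some $\Sigma_{Q'}$. Then $U_{Q'}/U_Q\to1$, and so $Q'=Q$.
\end{proof}

\section{Proof of Theorem \ref{thm:top}}\label{sec:top}

Let $\gamma<1$, so that $\Lambda$ is the same for all translators. The point to be addressed is that the rank of $Q$ can drop in a limit.

\begin{lemma}\label{lem:induct}
Let $Q_i\in\mathcal Q$ and $v_i=v_{Q_i}$. Along a subsequence, there is a sequence $P_i$ adapted to $v_i$ such that $P_i-Q_i\to0$ and $\tau(P_i)$ is bounded above.
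\end{lemma}

\begin{proof}
Along a subsequence the $Q_i$ have constant rank, and then $P_i=Q_i$ is adapted. Suppose that $P_i$ is adapted, has $k$-dimensional kernels, and satisfies $\tau_i=\tau(P_i)\to\infty$. We will find an adapted sequence with larger kernels that differs from $P_i$ by $o(1)$. The lemma then follows in at most $n$ steps, because $\tau(0)$ is a constant.

Use coordinates in which the matrices $B_i$ of $P_i$ are diagonal. Since $|\Gamma_i|\le1$, we have $B_i\ge\tau_iL_i^{-2}$. Together with $L_i^{2k-\gamma}=\tau_i^k\det B_i$, this gives $L_i^{2n-\gamma}\ge\tau_i^n$. Hence
\begin{equation}\label{eq:small}
L_i\to\infty,\qquad\tau_i/L_i^2\to0 .
\end{equation}
So the limit $w$ in Lemma \ref{lem:descend}(a) has $\epsilon=0$, and $\Gamma\ne0$ is diagonal. Let $y^\sharp$ consist of those coordinates of $y''$ that span $\ker\Gamma$. Let $y^\flat\in\R^{k'}$ consist of all the other coordinates of $y$. Then $k'>k$, and the weight of $w$ is $|Ay^\flat|^{-\gamma}$ with $A$ diagonal and invertible.

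For a vector $e$ in the $y^\sharp$-space, $w(\cdot+e)$ has the same weight and the same asymptotics as $w$. By Proposition \ref{prop:uniq}, $w(\cdot+e)-w$ is affine. Thus $w-V$ is the sum of a function of $y^\flat$ and a polynomial of degree at most two, each of whose monomials involves $y^\sharp$. The bound $w-V=O((1+V)^{1-\delta})$ excludes the quadratic monomials. The condition $w\ge0=w(0)$ excludes the linear ones. So
\[
w=\varphi(y^\flat)+\tfrac12|y^\sharp|^2 .
\]

After a diagonal change of $y^\flat$, Lemma \ref{lem:homog} applies to $\varphi$. Hence the model of rank $k'$ is a limit of diagonal rescalings of $w$. By \eqref{eq:small} and a diagonal argument, it is also a limit of $v_i(T_iy)/t_i$, where $T_i$ is diagonal, $|T_i|\to\infty$, and $T_i=t_i^{1/2}B_i^{-1/2}$ on the $y^\sharp$-space. Lemma \ref{lem:convert} now gives an adapted sequence. It is obtained from $P_i$ by replacing with $0$ the eigenvalues that belong to $y^\flat$. Each of these is either $0$ or of the form $\tau_i(L_i\Gamma_{i,j})^{-2}$, where $\Gamma_{i,j}$ has a nonzero limit. They tend to $0$ by \eqref{eq:small}.
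\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:top}]
The tip of a translator depends continuously on the translator, and height functions converge if and only if their duals do. So, by Theorem \ref{thm:class}, it suffices to show that $Q\mapsto v_Q$ is a homeomorphism onto its image. Let $v_i=v_{Q_i}$. Given any subsequence, take $P_i$ from Lemma \ref{lem:induct} and put $\tau_i=\tau(P_i)$.

If $v_i\to v_Q$, then $P_i$ subconverges to $Q$ by Lemma \ref{lem:descend}(b). Hence $Q_i\to Q$.

Conversely, let $Q_i\to Q$. Then $\tau_i$ and $B_i$ are bounded above, while $\tau_i^k\det B_i=L_i^{2k-\gamma}\ge1$. So $\tau_i$ and $B_i$ are also bounded away from $0$. By Lemma \ref{lem:descend}(a), $v_i$ subconverges to a solution that satisfies \eqref{eq:asym} for $Q=\lim P_i$. Hence $v_i\to v_Q$.

Finally, taking the trace-free part maps $\mathcal Q$ homeomorphically onto the space of trace-free quadratic forms. This space has dimension $\frac{n(n+1)}2-1$. Adding the $n+1$ translations gives $\frac{n(n+3)}2$.
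\end{proof}

\end{document}
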